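\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\tmin}{\Theta_{\min}}
\newcommand{\Sh}{\mathcal{S}_h}
\newcommand{\Th}{\mathcal{T}_h}
\newcommand{\V}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dive}{\operatorname{div}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\begin{document}
\title[Scott--Vogelius elements in three and more dimensions]{The Scott--Vogelius finite elements on general meshes in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $k\ge6$ we identify the Scott--Vogelius pressure space on shape-regular tetrahedral meshes, and we show that the inf-sup constant is comparable, uniformly in $h$ and $k$, to a local quantity $\tmin$ of the mesh. Both statements fail for $k=5$. In dimension $d$ they hold for $k\ge\max\{2d,2^{d-1}+1\}$.
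\end{abstract}

\maketitle

\section{Introduction}

The method of Scott and Vogelius \cite{SV,Vog} approximates the Stokes velocity by continuous piecewise polynomials of degree $k$ and uses their divergences as pressures. Guzm\'an and Scott \cite{GS} proved that on shape-regular triangulations of a polygon, and for $k\ge4$, its inf-sup constant $\beta$ is at least $c(k)\tmin$, where $\tmin$ measures how close the non-singular vertices are to being singular. They described a general result in three dimensions as out of reach, one obstacle being the notion of a singular vertex. In this paper we define $\tmin$ for simplicial meshes in any dimension $d$, describe the pressure space by local conditions, and prove
\begin{equation}\label{main}
C^{-1}\tmin\le\beta\le C\,\tmin\qquad\text{for all }k\ge k_d:=\max\{2d,\,2^{d-1}+1\}.
\end{equation}
Here $C$ depends only on the domain and the shape regularity, and not on $k$. Note that $k_2=4$ and $k_3=6$. Singular edges and vertices are allowed. The lower bound comes from solving $\dive v=q$ with a bound from $L^r$ to $W^{1,r}$, for any $1<r<\infty$. In three dimensions $\tmin$ is computed from the dihedral angles at each edge and from two small matrices at each vertex.

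The planar theory has advanced since \cite{GS}. Ainsworth and Parker \cite{AP} removed the dependence on $k$, Gr\"a\ss le, Bohne and Sauter \cite{GBS} proved the upper bound, and Parker and S\"uli \cite{PS} treated $r\ne2$. So our results are new only for $d\ge3$. There, stability has been proved on split meshes (for instance \cite{Z05,GN}) and on Freudenthal meshes. For the latter, Zhang \cite{Z11} treated $k\ge6$, and the cases $k=4,5$, conjectured in \cite{FMS}, were recently settled in \cite{DMYZ,LL}. On general tetrahedral meshes, Neilan \cite{N} obtained a stable pair for $k\ge6$ by imposing extra smoothness at edges and vertices. We know of no earlier stability result for the unmodified pair on general tetrahedral meshes. Nor do we know of a bound uniform in $k$, even for a single tetrahedron.

We follow the three steps of \cite{GS}. Given a pressure $q$, a field $v_1$ matches its element averages, a field $v_2$ matches what is left at the vertices, and element bubbles give $v_3$ with
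\[
\dive(v_1+v_2+v_3)=q .
\]
The last two steps need new arguments. The field $v_2$ must now match the pressure on all faces of codimension two. We build it from Taylor terms at the vertices, then at the edges, and so on, halving the number of terms each time. This pattern is borrowed from the theory of smooth finite elements \cite{N,HLW,CH}. No classification of singular configurations is needed, because the admissible Taylor terms are described as the range of a matrix (as the vertex values are in \cite{LL}). The errors created at each stage are themselves divergences, and so the factor $1/\tmin$ is paid only once. For $v_3$ we start from an averaged ray integral that vanishes on one facet (compare \cite{CM}). The other boundary conditions are imposed by one-dimensional operators that intertwine with the divergence and do not raise the degree.

The Taylor terms at different vertices must not interfere, which leads to $k\ge2^{d-1}+1$. The condition $k\ge2d$ is used to correct fluxes. We show that $k_3=6$ cannot be lowered on general meshes. We do not know whether $k_d$ is optimal for $d\ge4$.

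Section \ref{prelim} defines $\tmin$ and the pressure space. Section \ref{proof} proves the lower bound in \eqref{main}. Section \ref{sharp} contains the upper bound and the counterexample for $k=5$.

\section{Preliminaries}\label{prelim}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected Lipschitz polytope, and let $\{\Th\}_h$ be a shape-regular family of conforming simplicial meshes of $\Omega$. Fix $1<r<\infty$. The constants hidden in $\lesssim$ and $\simeq$ depend only on $d$, $r$, $\Omega$ and the shape regularity.

A \emph{face} is a subsimplex of any dimension, and a \emph{facet} is a face of codimension one. The faces of codimension at least two form the set $\Sh$. Let $\lambda_a$ be the piecewise linear Lagrange basis function of the vertex $a$. For a face $f$ with vertex set $\V(f)$ put
\[
\Th(f)=\{T\in\Th:f\subset T\},\quad \Omega_h(f)=\bigcup_{T\in\Th(f)}T,\quad
b_f=\prod_{a\in\V(f)}\lambda_a,\quad \sigma_f=1-\sum_{a\in\V(f)}\lambda_a,
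\]
and $h_f=\operatorname{diam}\Omega_h(f)$. Let $\pi_f$ be the orthogonal projection onto the affine hull of $f$, and write $y^\perp=y-\pi_fy$.

A polynomial of degree at most $n$ on a simplex is, in a unique way, a \emph{form} (homogeneous polynomial) of degree $n$ in the barycentric coordinates. It \emph{vanishes to order $m$} on a face $f$ if its derivatives of order less than $m$ vanish there. Equivalently, every monomial of the form has degree at least $m$ in the $\lambda_a$ with $a\notin\V(f)$. For piecewise polynomials this is understood on each $T\in\Th(f)$.

Let $f\in\Sh$ have codimension $c$. Let $H_f^i$ be the space of functions on $\Omega_h(f)$ that are, on each simplex, homogeneous polynomials of degree $i$ in $y^\perp$. For $j\ge1$ let
\[
W_f^j=\{w\in[H_f^j]^d:\ w\text{ is continuous, and }w=0\text{ on all boundary facets containing }f\}.
\]
We give $H_f^i$ the norm of $L^2(\Omega_h(f))$, and $W_f^j$ the norm $\|\nabla w\|_{L^2(\Omega_h(f))}$. Finally, set $m_c=2^{c-2}$.

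\begin{Def}
Let $\Theta_j(f)$ be the smallest positive singular value of $\dive:W_f^j\to H_f^{j-1}$, or $1$ if this map is zero. Define
\[
\Theta(f)=\min_{1\le j\le m_c}\Theta_j(f),\qquad \tmin=\min_{f\in\Sh}\Theta(f).
\]
\end{Def}

These numbers lie in $(0,\sqrt d\,]$, are invariant under dilations, and do not involve $k$. For a piecewise polynomial $q$ and a point $x\in f$, the normal Taylor term $J_f^iq(x)\in H_f^i$ is
\[
\big(J_f^iq(x)\big)(y)=\frac1{i!}\,D^i(q|_T)(x)[y^\perp,\dots,y^\perp],\qquad y\in T\in\Th(f).
\]
With $P^k$ denoting polynomials of degree at most $k$, the finite element spaces are
\begin{align*}
V_h^k&=\{v\in[H_0^1(\Omega)]^d:\ v|_T\in[P^k(T)]^d\text{ for all }T\in\Th\},\\
Q_h^{k-1}&=\Big\{q:\ q|_T\in P^{k-1}(T)\text{ for all }T\in\Th,\ \int_\Omega q=0,\text{ and \eqref{cond} holds}\Big\},
\end{align*}
where the local conditions are
\begin{equation}\label{cond}
J_f^{j-1}q(x)\in\dive W_f^j\qquad\text{for all }f\in\Sh,\ x\in f,\ 1\le j\le m_{\operatorname{codim}f}.
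\end{equation}

\begin{lemma}\label{incl}
For every $k\ge1$ we have $\dive V_h^k\subset Q_h^{k-1}$.
\end{lemma}

This is immediate from a more precise statement.

\begin{lemma}\label{taylor}
Let $f\in\Sh$, $x\in f$ and $1\le j\le m_d$. Let $v$ be a continuous piecewise polynomial field on $\Omega_h(f)$ that vanishes on the boundary facets containing $f$. There is $L_xv\in W_f^j$ with
\[
\dive L_xv=J_f^{j-1}(\dive v)(x).
\]
The coefficients of $L_xv$ are linear combinations of the derivatives of order $j$ of the $v|_T$ at $x$, with bounded weights that do not depend on $x$.
\end{lemma}

In codimension two the definitions reduce to the familiar ones. Number $\Th(f)=\{T_1,\dots,T_N\}$ consecutively around $f$, and let $\theta_i$ be the dihedral angle of $T_i$ at $f$. Let $I=\{1,\dots,N-1\}$ if $f\subset\partial\Omega$. Otherwise let $I=\{1,\dots,N\}$, with indices modulo $N$. Put
\[
s(f)=\max_{i\in I}|\sin(\theta_i+\theta_{i+1})|,\qquad A_f(g)=\sum_{i=1}^N(-1)^ig|_{T_i}\quad(g\in H_f^0),
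\]
with $s(f)=0$ if $I$ is empty. We call $f$ \emph{singular} if $s(f)=0$.

\begin{lemma}\label{codim2}
Let $f$ have codimension two. If $f$ is singular, then $\dive W_f^1=\ker A_f$ and $\Theta(f)\simeq1$. Otherwise $\dive W_f^1=H_f^0$ and $\Theta(f)\simeq s(f)$.
\end{lemma}

Lemmas \ref{taylor} and \ref{codim2} are proved in the appendix. For $d=2$ we thus recover the pressure space of \cite{GS} and, up to constants, its $\tmin$. For $d=3$, condition \eqref{cond} asks that the alternating sum of $q$ vanish along each singular edge, and that the constant and linear Taylor terms of $q$ at each vertex $z$ lie in $\dive W_z^1$ and $\dive W_z^2$.

The vertex conditions do not follow from the edge conditions. Take three points $y_i$ in the plane $x_3=0$ that surround $z=0$, and form six tetrahedra around $z$ using the apexes $(0,0,1)$ and $(\xi,-1)$. If $\xi\in\R^2$ is parallel to no $y_i$, then no edge at $z$ is singular. For $w\in W_z^1$, the jumps of $\dive w$ across the three horizontal facets equal a common constant minus $\xi\cdot\nabla(w_3|_{x_3=0})$. On the three-dimensional space of traces $w_3|_{x_3=0}$, the map $\xi\cdot\nabla$ has a nontrivial kernel, and its range contains the constants. So the three jumps satisfy a linear relation, and $\dive W_z^1\ne H_z^0$.

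\begin{Def}
The inf-sup constant is
\[
\beta=\inf_{0\ne q\in\dive V_h^k}\ \sup_{0\neq v\in V_h^k}\frac{\int_\Omega q\dive v}{\|q\|_{L^2(\Omega)}\|\nabla v\|_{L^2(\Omega)}}.
\]
\end{Def}

Thus $\beta$ is the smallest positive singular value of $\dive$ on $V_h^k$. Its reciprocal is the least $C$ such that each $q\in\dive V_h^k$ has a preimage with $\|\nabla v\|_{L^2(\Omega)}\le C\|q\|_{L^2(\Omega)}$.

\section{Establishing the inf-sup condition}\label{proof}

\subsection{Preliminary stability results}

We need two results. The first is standard.

\begin{proposition}\label{BR}
For each $q\in L^r(\Omega)$ with mean zero there is $v\in V_h^d$ such that $\int_T\dive v=\int_Tq$ for all $T\in\Th$ and $\|\nabla v\|_{L^r(\Omega)}\lesssim\|q\|_{L^r(\Omega)}$.
\end{proposition}

One solves $\dive u=q$ in $[W_0^{1,r}(\Omega)]^d$ by Bogovskii's theorem \cite[Theorem III.3.1]{Galdi}, takes the Scott--Zhang interpolant \cite{SZ}, and restores the fluxes with the Bernardi--Raugel bubbles \cite{BR}. This is the only place where our constants depend on $\Omega$.

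The second result concerns a single simplex. With a constant that depends on $k$, it is in \cite{Vog} for $d=2$ and in \cite{N} for $d=3$.

\begin{proposition}\label{bubble}
Let $k\ge1$ and $T\in\Th$. Suppose $q\in P^{k-1}(T)$ has mean zero and vanishes on the faces of $T$ of codimension two. Then there is $v\in[P^k(T)]^d$ with
\[
v=0\text{ on }\partial T,\qquad\dive v=q,\qquad\|\nabla v\|_{L^r(T)}\lesssim\|q\|_{L^r(T)}.
\]
\end{proposition}

The proof uses three lemmas and the following way of extending operators. Let $J$ index at least two of the barycentric coordinates of a simplex. Put $\ell=\sum_{a\in J}\lambda_a$ and $\mu=(\lambda_a/\ell)_{a\in J}$, so that $\mu$ ranges over a standard simplex $\Delta_J$. A \emph{$J$-slice} is a set on which the remaining coordinates $\lambda'$ are fixed. An operator on $\Delta_J$ acts on each slice through the variable $\mu$. Lebesgue measure is a product measure in $(\mu,\lambda')$, so $L^r$ bounds are preserved. The forms of degree $n$ are exactly the sums
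\begin{equation}\label{slice}
\sum_{|\alpha|\le n}(\lambda')^\alpha\,\ell^{\,n-|\alpha|}\varphi_\alpha(\mu),\qquad\deg\varphi_\alpha\le n-|\alpha|,
\end{equation}
and the $\varphi_\alpha$ are unique. Hence an operator that does not raise the degrees of the $\varphi_\alpha$ produces a form of degree $n$. It also preserves divisibility by powers of $\lambda_a$ for $a\notin J$.

The first lemma makes a polynomial vanish on all facets but one. Rational cut-offs of a similar kind appear in \cite{FW}.

\begin{lemma}\label{cut}
Let $\Sigma$ be a simplex with barycentric coordinates $\sigma,\lambda_1,\dots,\lambda_\nu$. Let $\kappa\ge0$, let $M\ge1$ be an integer, and put $b=\lambda_1\cdots\lambda_\nu$. Let $G(\sigma,\lambda)$ be a form such that $b^M$ divides $G(0,\lambda)$. Then there is a form $\widetilde G$ of the same degree, divisible by $b^M$, with
\[
\widetilde G(0,\lambda)=G(0,\lambda),\qquad\int_\Sigma|\widetilde G|^r\sigma^\kappa\le C(\nu,M,\kappa,r)\int_\Sigma|G|^r\sigma^\kappa .
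\]
\end{lemma}

\begin{proof}
Fix $\rho\in C_c^\infty(0,1)$ with integral one, and set $H\varphi(s)=\int_0^1\rho(t)\varphi(ts)\,dt$. Let $Z\varphi=H\varphi-p$, where $p\in\operatorname{span}\{s,\dots,s^M\}$ is chosen so that $Z\varphi$ vanishes to order $M$ at $s=1$. The operator $H$ is bounded on $L^r((0,1),s^\kappa ds)$ by Minkowski's inequality. The derivatives of $H\varphi$ at $1$ are integrals of $\varphi$ against functions in $C_c^\infty(0,1)$, so $Z$ is bounded as well. Moreover, $Z\varphi(0)=\varphi(0)$, $Z$ preserves $P^i$ for $i\ge M$, and $Z$ annihilates $\operatorname{span}\{s,\dots,s^M\}$.

Apply $Z$ on the slices of the pair $(\sigma,\lambda_a)$, with $\ell=\sigma+\lambda_a$ and $s=\sigma/\ell$. This is bounded in the weighted norm, since $\sigma^\kappa=\ell^\kappa s^\kappa$. Consider a monomial of $G$, and its factor $\lambda_a^i\sigma^j=\ell^{i+j}(1-s)^is^j$. If $i+j\ge M$, this factor becomes a form of degree $i+j$ that is divisible by $\lambda_a^M$. If $i+j<M$, then $j\ge1$ by hypothesis, and the monomial is annihilated. The values at $\sigma=0$ and the other exponents are unchanged. It remains to do this for $a=1,\dots,\nu$ in turn.
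\end{proof}

The second lemma provides the operators that will impose boundary conditions.

\begin{lemma}\label{oned}
Let $E=\{0\}$ or $E=\{0,1\}$. There are linear operators $A$ and $B$ on the polynomials on $(0,1)$ with the following properties.
\begin{enumerate}
\item[(i)] $(B\varphi)'=A(\varphi')$, and both $A\varphi$ and $B\varphi$ vanish on $E$.
\item[(ii)] Put $\Gamma\varphi=B(s\varphi)-sA\varphi$. Each $X\in\{A,B,\Gamma\}$ does not raise the degree, and satisfies $\|X\varphi\|_{L^r}\lesssim\|\varphi\|_{L^r}$ and $\|(X\varphi)'\|_{L^r}\lesssim\|\varphi'\|_{L^r}$.
\item[(iii)] Consider the polynomials $q$ that vanish on $E$ and, if $E=\{0,1\}$, have mean zero. On these there is a linear operator $R$ with $ARq=q$, $\deg Rq\le\deg q$ and $\|Rq\|_{L^r}\lesssim\|q\|_{L^r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $E=\{0\}$, let $\omega=s^2$ and $\Pi=0$. If $E=\{0,1\}$, let $\omega=s^2(1-s)^2$, and define $\Pi\varphi\in\operatorname{span}\{s^2,s^3\}$ by
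\[
\int_0^1\omega\,(\varphi-\Pi\varphi)''\,p=0\qquad\text{for all }p\in P^1 .
\]
Then $\Pi$ does not raise the degree, and two integrations by parts show that it is bounded on $L^r$. With $\psi=\varphi-\Pi\varphi$ define
\[
B\varphi(s)=\frac1{\omega(s)}\int_0^s(s-t)\,\omega(t)\psi''(t)\,dt .
\]
When $1\in E$, the lower limit may be replaced by $1$. So the integral vanishes to order four on $E$. Hence $B\varphi$ is a polynomial that vanishes to order two on $E$, with $\deg B\varphi\le\deg\varphi$. Also $BP^1=0$, so the identity in (i) defines $A$, and (i) holds.

Integration by parts gives
\[
B\varphi(s)=\psi(s)+\int_0^1K(s,\tau)\psi(s\tau)\,d\tau,\qquad
K(s,\tau)=\frac{s^2(1-\tau)\omega''(s\tau)-2s\,\omega'(s\tau)}{\omega(s)} .
\]
The kernel is smooth for $0\le s\le1$ if $E=\{0\}$, and for $0\le s\le\frac12$ otherwise. In the latter case the reflected formula holds on $[\frac12,1]$. Since $\int_0^1\tau^{-1/r}d\tau<\infty$, Minkowski's inequality shows that $B$ is bounded on $L^r$, $W^{1,r}$ and $W^{2,r}$. So $A$, $B$ and $\Gamma$ are bounded on $L^r$ and $W^{1,r}$. All three annihilate constants, which gives the bounds in (ii). The coefficient of $s^{n+1}$ in $B(s^{n+1})$ equals that of $s^n$ in $A(s^n)$, so $\Gamma$ does not raise the degree.

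For (iii), the polynomial $Q(s)=\int_0^sq$ is divisible by $\omega$, and so is $\omega'q$. Put
\[
Rq=q+\int_{1/2}^s\frac{2\omega'q+\omega''Q}{\omega}\,dt .
\]
This is a polynomial of degree at most $\deg q$, and $\omega(Rq)'=(\omega Q)''$. If $\varphi'=Rq$, it follows that $\Pi\varphi=0$ and $B\varphi=Q$. Thus $ARq=q$. With $\delta=\operatorname{dist}(\cdot,E)$, the integrand is bounded by $C(|q|+|Q|/\delta)/\delta$. By Hardy's inequality and its dual, $\|Q/\delta\|_{L^r}\lesssim\|q\|_{L^r}$ and $g\mapsto\int_{1/2}^sg/\delta$ is bounded on $L^r$. This bounds $R$.
\end{proof}

The third lemma will supply the mean value condition in (iii). Let $E_J$ denote the average over $\Delta_J$. Let $\omega_J$ be the multiple of $\prod_{a\in J}\mu_a$ with average one, and put $P_J\varphi=\omega_JE_J\varphi$. Call an operator on $\Delta_J$ \emph{admissible} if it is bounded on $L^r$ and maps polynomials divisible by $\omega_J$ to such polynomials without raising the degree. By \eqref{slice}, an admissible operator for a subset of $J$, acting on slices, is admissible for $J$. This applies in particular to $P_{J'}$ with $J'\subset J$.

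\begin{lemma}\label{mix}
There are admissible operators $U_{ab}$ on $\Delta_J$ such that
\[
\mathrm{Id}-P_J=\sum_{\{a,b\}\subset J}(\mathrm{Id}-P_{\{a,b\}})U_{ab}.
\]
\end{lemma}

\begin{proof}
We use induction on $n=|J|$, the case $n=2$ being trivial. For $n\ge3$ choose $a\ne b$ in $J$, and put $P'=P_{J\setminus\{a\}}$, $P''=P_{J\setminus\{b\}}$ and $S=P'P''$. These operators preserve integrals, are contractions on $L^1$, and are bounded on $L^\infty$.

We first show that $S$ is compact. We have $P''\varphi=\omega_{J\setminus\{b\}}\,g(\mu_b)$ with $g=E_{J\setminus\{b\}}\varphi$. Under the uniform measure, $(\mu_a,\mu_b)$ has density proportional to $(1-\mu_a-\mu_b)^{n-3}$. The marginal densities are proportional to $(1-\mu_a)^{n-2}$ and $(1-\mu_b)^{n-2}$. So the map $g\mapsto E_{J\setminus\{a\}}(\omega_{J\setminus\{b\}}g)$, between the $L^2$ spaces of the marginals, has squared Hilbert--Schmidt norm at most a constant times
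\[
\iint_{\mu_a+\mu_b<1}\frac{(1-\mu_a-\mu_b)^{2n-6}\,d\mu_a\,d\mu_b}{(1-\mu_a)^{n-2}(1-\mu_b)^{n-2}}
\le\iint_{\mu_a+\mu_b<1}\frac{d\mu_a\,d\mu_b}{(1-\mu_a)(1-\mu_b)}<\infty .
\]
Thus $S$ is compact on $L^2$. An operator that is compact on $L^2$ and bounded on $L^1$ and $L^\infty$ is compact on $L^r$ \cite{Kr}.

Suppose $S\varphi=\varphi$ and $\int\varphi=0$. Then $\|P'P''\varphi\|_{L^1}=\|P''\varphi\|_{L^1}$, so $P''\varphi$ has one sign on almost every slice $\mu_a=t$. This means that $g$ has one sign on $(0,1-t)$ for almost every $t$, and hence on $(0,1)$. As $\int P''\varphi=0$, we get $P''\varphi=0$ and $\varphi=0$.

By the Fredholm alternative, $\mathrm{Id}-S$ is invertible on the mean zero functions in $L^r$. The mean zero polynomials divisible by $\omega_J$, up to any given degree, form a finite-dimensional invariant subspace, so the inverse preserves this subspace too. Hence $U=(\mathrm{Id}-S)^{-1}(\mathrm{Id}-P_J)$ is admissible, and
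\[
\mathrm{Id}-P_J=(\mathrm{Id}-P'')U+(\mathrm{Id}-P')P''U .
\]
Now apply the induction hypothesis to $\mathrm{Id}-P''$ and $\mathrm{Id}-P'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bubble}]
By an affine Piola transform we may assume that $\lambda_i=x_i$ for $1\le i\le d$ and $\lambda_0=1-\sum_i x_i$. Let $F_i$ be the facet $\lambda_i=0$, and let $b=\lambda_0\cdots\lambda_d$. Norms are those of $L^r(T)$.

\emph{Step 1: reduction to one facet.} Lemma \ref{cut}, with $\sigma=\lambda_i$, $M=1$ and $\kappa=0$, gives $q_i\in P^{k-1}$ that is divisible by $b/\lambda_i$, equals $q$ on $F_i$, and has $\|q_i\|\lesssim\|q\|$. The difference $q-\sum q_i$ is divisible by $b$, and we absorb it in $q_0$. If $k\le d$ this shows that $q=0$. Otherwise choose $c_i$ so that $q_i-c_ib/\lambda_i$ has mean zero. Then $|c_i|\lesssim\|q\|$ and $\sum c_i=0$. Hence $\sum c_ib/\lambda_i=\dive(bu)$ for the constant vector $u$ with $u\cdot\nabla\lambda_i=c_i$. By symmetry, it suffices to treat a mean zero $q$ that is divisible by $\lambda_1\cdots\lambda_d$.

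\emph{Step 2: reduction to one direction.} Let $J=\{1,\dots,d\}$, and write $P_Jq=\omega_J(x/\ell)g(\ell)$ with $\ell=\sum_i x_i$. The field
\[
v(x)=x\int_0^1t^{d-1}(P_Jq)(tx)\,dt=x\,\omega_J(x/\ell)\,G(\ell),\qquad G(\ell)=\int_0^1t^{d-1}g(t\ell)\,dt,
\]
is a polynomial of degree at most $k$ with divergence $P_Jq$. It vanishes on $F_1,\dots,F_d$. It vanishes on $F_0$ because $\int_T q=0$ gives $G(1)=0$. Since $\ell G'=g-dG$, we have $|\nabla v|\lesssim|g|+|G|$. Minkowski's inequality gives $\|G\|\le\|g\|\int_0^1t^{d-1-d/r}dt\lesssim\|q\|$. This disposes of $P_Jq$. By Lemma \ref{mix} and symmetry, it remains to treat a $q$ that is divisible by $\lambda_1\cdots\lambda_d$ and has mean zero on every $\{1,2\}$-slice.

\emph{Step 3: an operator on vector fields.} Fix $l\in\{2,\dots,d\}$, and put $\ell=\lambda_1+\lambda_l$ and $s=\lambda_l/\ell$. Let $A_l,B_l,\Gamma_l,R_l$ be the operators of Lemma \ref{oned}, acting on $\{1,l\}$-slices. We take $E=\{0,1\}$ for $l=2$ and $E=\{0\}$ for $l>2$. For a field $w$ write $w_i=w\cdot\nabla\lambda_i$ and $\bar w=\sum_aw_a$, where $a$ runs over $\{0,\dots,d\}\setminus\{1,l\}$. In the coordinates $(s,(\lambda_a)_a)$,
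\begin{equation}\label{duffy}
\dive w=\frac1\ell\,\partial_s(w_l+s\bar w)+\sum_a\partial_aw_a-\frac{\bar w}\ell,\qquad
|\nabla\varphi|\simeq\frac1\ell|\partial_s\varphi|+\sum_a|\partial_a\varphi| .
\end{equation}
Define $u=\mathcal A_lw$ through its $d$ independent components
\[
u_a=A_lw_a,\qquad u_l=B_lw_l+\Gamma_l\bar w .
\]
Then $u_l+s\bar u=B_l(w_l+s\bar w)$. By \eqref{duffy}, \eqref{slice} and Lemma \ref{oned},
\[
\dive\mathcal A_lw=A_l\dive w,\qquad\|\nabla\mathcal A_lw\|\lesssim\|\nabla w\|,\qquad\deg\mathcal A_lw\le\deg w .
\]
The field $\mathcal A_lw$ vanishes on $F_l$, and also on $F_1$ if $l=2$. For $a\notin\{1,l\}$ it vanishes on $F_a$ whenever $w$ does.

\emph{Step 4: the solution.} Put $p=R_d\cdots R_3R_2\,q$. This is well defined: $q$ satisfies the hypothesis of $R_2$ on each slice, and $R_l$ preserves divisibility by $\lambda_{l+1}\cdots\lambda_d$. We have $p\in P^{k-1}$ and $\|p\|\lesssim\|q\|$. Extend $p$ by zero outside $T$. Fix a smooth $\rho$ with integral one and compact support in the interior of $F_0$, and set
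\[
w(x)=-\int_{F_0}\rho(y)\,y\int_0^\infty p(x+ty)\,dt\,dy .
\]
Then $\dive w=p$. For $x\in T$ the inner integral runs over $0\le t\le\lambda_0(x)$, so $w|_T$ is a polynomial of degree at most $k$ that vanishes on $F_0$. Also, $w$ is the convolution of $p$ with a kernel that is homogeneous of degree $1-d$ and smooth away from the origin. For such kernels the Calder\'on--Zygmund theorem \cite{Stein} gives $\|\nabla w\|\lesssim\|p\|$. By Step 3, the field $v=\mathcal A_2\mathcal A_3\cdots\mathcal A_dw$ vanishes on every facet, has degree at most $k$, and satisfies $\|\nabla v\|\lesssim\|q\|$. Finally, $\dive v=A_2\cdots A_d\,p=q$.
\end{proof}

\subsection{Interpolating on faces: fundamental vector fields}

Our fundamental vector fields are products $Gw$, where $w\in W_f^j$ and $G$ is a polynomial of degree at most $k-j$ in $(\lambda_a)_{a\in\V(f)}$ that is divisible by $b_f$. Extended by zero outside $\Omega_h(f)$, such a field belongs to $V_h^k$. Indeed, $b_f$ vanishes on every face that does not contain $f$, and $w$ vanishes on the boundary facets that do. The next lemma provides $G$. Its last step, in which one divides by barycentric coordinates before averaging, is an idea of Mu\~noz-Sola \cite{MS}.

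\begin{lemma}\label{lift}
Let $f\in\Sh$ have codimension $c$, and suppose $h_f=1$. Let $1\le j\le m_c$ and $1\le M\le\min\{2m_c,k-j\}$. Let $g=\sum_i(\partial^{\gamma_i}p_i)|_f$ be a finite sum with $|\gamma_i|=j-1$, $p_i\in P^{k-1}(T_i)$ and $T_i\in\Th(f)$. Suppose that $g$, as a form of degree $k-j$, is divisible by $b_f^M$. Then there is a polynomial $G$ of degree at most $k-j$ in $(\lambda_a)_{a\in\V(f)}$, divisible by $b_f^M$, such that $G=g$ on $f$ and
\[
\|\sigma_f^{j-1}G\|_{L^r(\Omega_h(f))}+\|\sigma_f^{j}\nabla G\|_{L^r(\Omega_h(f))}\lesssim\sum_i\|p_i\|_{L^r(T_i)} .
\]
\end{lemma}

\begin{proof}
Let $\nu=d+1-c$. For $\lambda=(\lambda_a)_{a\in\V(f)}\in\R^\nu$ put $\sigma=\sigma(\lambda)=1-\sum\lambda_a$, and let $\Sigma=\{\lambda\ge0,\ \sigma\ge0\}$. A point of $T\in\Th(f)$ has barycentric coordinates $(\lambda,\sigma\mu)$, with $\lambda\in\Sigma$ and $\mu$ in a standard $(c-1)$-simplex. The volume element is $\simeq\sigma^{c-1}d\lambda\,d\mu$. So we must bound $|G|+\sigma|\nabla G|$ in the norm $\|\cdot\|_*$ of $L^r(\Sigma,\sigma^{(j-1)r+c-1}d\lambda)$.

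For fixed $\eta$ in the interior of $\Sigma$, the affine map $\lambda\mapsto\lambda+\sigma(\lambda)\eta$ sends $\Sigma$ into itself. Its Jacobian is $\sigma(\eta)$, and it multiplies $\sigma$ by $\sigma(\eta)$. Hence, for $\varphi\ge0$ and $\kappa\ge0$,
\begin{equation}\label{change}
\int_\Sigma\varphi(\lambda+\sigma\eta)\,\sigma^\kappa\,d\lambda\le\sigma(\eta)^{-\kappa-1}\int_\Sigma\varphi\,\sigma^\kappa\,d\lambda .
\end{equation}

First we extend a single term $(\partial^\gamma p)|_f$ with $p\in P^{k-1}(T)$. Take $\rho_T\in C_c^\infty(\operatorname{int}T)$ with integral one, mapped from a fixed function on the reference simplex. With $X(\lambda,y)=\sum_{a\in\V(f)}\lambda_aa+\sigma y$, consider
\[
\int_T\rho_T(y)\,(\partial^\gamma p)(X(\lambda,y))\,dy=(-\sigma)^{1-j}\int_T\partial^\gamma\rho_T(y)\,p(X(\lambda,y))\,dy .
\]
The left side is a polynomial in $\lambda$ of degree at most $k-j$ that equals $\partial^\gamma p$ on $f$. If $y$ has parameters $(\eta,\mu)$, then $X(\lambda,y)$ has parameters $(\lambda+\sigma\eta,\mu)$. So H\"older's inequality and \eqref{change}, with $\kappa=c-1$, bound the norm $\|\cdot\|_*$ of the right side by $C\|p\|_{L^r(T)}$.

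Sum these extensions over $i$, and apply Lemma \ref{cut} to the resulting form of degree $k-j$. We obtain $G_1$, divisible by $b_f^M$ and equal to $g$ on $f$, with $\|G_1\|_*\lesssim\sum\|p_i\|_{L^r(T_i)}$.

Finally, fix $\rho\in C_c^\infty(\operatorname{int}\Sigma)$ with integral one, and put
\[
G(\lambda)=b_f(\lambda)^M\int_\Sigma\rho(\eta)\,\frac{G_1}{b_f^M}(\lambda+\sigma\eta)\,d\eta
=\int_\Sigma\sigma^{-\nu}\rho\Big(\frac{\xi-\lambda}{\sigma}\Big)\prod_a\Big(\frac{\lambda_a}{\xi_a}\Big)^MG_1(\xi)\,d\xi .
\]
By the first expression, $G$ has the required degree, divisibility and values on $f$. On the support of the kernel in the second expression we have $\xi_a\ge\lambda_a$ and $\xi_a\gtrsim\sigma$. So the kernel is $O(\sigma^{-\nu})$, and its gradient in $\lambda$ is $O(\sigma^{-\nu-1})$. Therefore
\[
|G|+\sigma|\nabla G|\lesssim\int_{\operatorname{supp}\rho}|G_1(\lambda+\sigma\eta)|\,d\eta ,
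\]
and \eqref{change} completes the proof.
\end{proof}

These fields are now combined into a global one.

\begin{lemma}\label{skeleton}
Let $k\ge k_d$ and $q\in Q_h^{k-1}$. There is $v\in V_h^k$ such that $q-\dive v$ vanishes on every $f\in\Sh$, $\int_T\dive v=0$ for all $T\in\Th$, and
\[
\|\nabla v\|_{L^r(\Omega)}\lesssim\tmin^{-1}\|q\|_{L^r(\Omega)} .
\]
\end{lemma}

\begin{proof}
We start from $v=0$ and go through stages $(c,j)$, where $c=d,d-1,\dots,2$ and, for each $c$, $j=1,\dots,m_c$. With $h$ the local mesh size, we maintain the bound
\begin{equation}\label{running}
\|\nabla v\|_{L^r(\Omega)}+\|h^{-1}v\|_{L^r(\Omega)}\lesssim\tmin^{-1}\|q\|_{L^r(\Omega)} .
\end{equation}
Write $p=q-\dive v$ and $m=m_c$. At the start of stage $(c,j)$ we require, for every face $f$ of codimension $c$ and every $T\in\Th(f)$:
\begin{enumerate}
\item[(a)] $p|_T$ vanishes to order $j-1$ on $f$;
\item[(b)] for $i<m$, the restriction to $f$ of each derivative of order $i$ of $p|_T$ vanishes to order $2m-i$ on the proper faces of $f$.
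\end{enumerate}
These conditions are empty for $(d,1)$. Since $m_c=2m_{c-1}$, condition (a) for $(c,m_c+1)$ implies both conditions for $(c-1,1)$. So it suffices to pass from $j$ to $j+1$.

Fix $f$ of codimension $c$, and scale so that $h_f=1$. Let $D$ be the divergence on $W_f^j$ and let $D^+$ be its Moore--Penrose inverse. Let $\{w_l\}$ be an orthonormal basis of $W_f^j$, a space of bounded dimension. Define polynomials $g_l$ on $f$ by
\begin{equation}\label{split}
\sum_lg_l(x)\,w_l=D^+J_f^{j-1}p(x)=D^+J_f^{j-1}q(x)-D^+D\,L_xv ,
\end{equation}
where the second equality is Lemma \ref{taylor}. By Lemma \ref{incl}, $p$ satisfies \eqref{cond}, and so
\begin{equation}\label{match}
\sum_lg_l(x)\dive w_l=J_f^{j-1}p(x).
\end{equation}
Put $M=2m-j+1$. Then $m+1\le M\le k-j$, because $k\ge2^{d-1}+1$. As a form of degree $k-j$, each $g_l$ is divisible by $b_f^M$. This follows from $M\le k-j$ if $f$ is a vertex, and from (b) otherwise.

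Now $\|D^+\|\le\tmin^{-1}$, whereas $\|D^+D\|\le1$. So \eqref{split} expresses $g_l$ as a combination of derivatives of order $j-1$ of the $q|_T$, with coefficients $O(\tmin^{-1})$, and of the entries of the $\nabla v|_T$, with coefficients $O(1)$. Let $G_l$ be the extension of $g_l$ given by Lemma \ref{lift}, and put $v_f=\sum_lG_lw_l\in V_h^k$. Since $|w_l|\lesssim\sigma_f^j$ and $|\nabla w_l|\lesssim\sigma_f^{j-1}$, we obtain, after scaling back,
\[
\|\nabla v_f\|_{L^r(\Omega)}+h_f^{-1}\|v_f\|_{L^r(\Omega)}\lesssim\tmin^{-1}\|q\|_{L^r(\Omega_h(f))}+\|\nabla v\|_{L^r(\Omega_h(f))} .
\]
Replace $v$ by $v+\sum_fv_f$, the sum being over the faces of codimension $c$. The patches have bounded overlap, so \eqref{running} persists.

We check (a) and (b). The field $w_l$ vanishes to order $j$ on $f$, and $G_l=g_l$ there. By \eqref{match} and (a), $p-\dive v_f$ therefore vanishes to order $j$ on $f$. On the proper faces of $f$, the field $v_f$ vanishes to order $M+j=2m+1$, so $\dive v_f$ satisfies (b) on $f$. If $f'\ne f$ has codimension $c$, then $v_f$ is divisible by $\lambda_a^{m+1}$ for some $a\notin\V(f')$. So $\dive v_f$ vanishes to order $m$ on $f'$, and it affects neither condition there. This completes the stage.

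After the last stage, $p$ vanishes on all faces of codimension two. For each interior facet $F$, with unit normal $n_F$, we subtract from $v$ the field
\[
\frac{\int_Fv\cdot n_F}{\int_Fb_F^2}\;b_F^2\,n_F .
\]
It has degree $2d\le k$, and its gradient vanishes on all faces in $\Sh$. By the trace inequality, \eqref{running} is preserved. All fluxes of $v$ are now zero, and hence so are the integrals $\int_T\dive v$.
\end{proof}

\subsection{The final step}

\begin{theorem}\label{lower}
Let $d\ge2$, $k\ge k_d$ and $1<r<\infty$. Then $\dive V_h^k=Q_h^{k-1}$. For every $q\in Q_h^{k-1}$ there is $v\in V_h^k$ with
\[
\dive v=q,\qquad\|\nabla v\|_{L^r(\Omega)}\le\frac C{\tmin}\|q\|_{L^r(\Omega)},
\]
where $C$ depends only on $d$, $r$, $\Omega$ and the shape regularity. In particular, $\beta\gtrsim\tmin$ uniformly in $h$ and $k$.
\end{theorem}

\begin{proof}
Take $v_1$ from Proposition \ref{BR}. By Lemma \ref{incl}, $q_1=q-\dive v_1$ lies in $Q_h^{k-1}$, and its element averages vanish. Lemma \ref{skeleton}, applied to $q_1$, gives $v_2$ with $\|\nabla v_2\|_{L^r(\Omega)}\lesssim\tmin^{-1}\|q\|_{L^r(\Omega)}$. On each simplex, $q_2=q_1-\dive v_2$ satisfies the hypotheses of Proposition \ref{bubble}. Hence $q_2=\dive v_3$ for some $v_3\in V_h^k$ with
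\[
\|\nabla v_3\|_{L^r(\Omega)}\lesssim\|q_2\|_{L^r(\Omega)}\lesssim\tmin^{-1}\|q\|_{L^r(\Omega)} .
\]
The field $v=v_1+v_2+v_3$ has the stated properties. The inclusion $\dive V_h^k\subset Q_h^{k-1}$ is Lemma \ref{incl}, and $r=2$ gives the bound for $\beta$.
\end{proof}

For the standard refinement procedures, $\tmin$ need not be computed.

\begin{corollary}
Suppose that the unit normals of all facets of the shape-regular family $\{\Th\}_h$ belong to one finite set. Then $\beta$ has a positive lower bound independent of $h$ and of $k\ge k_d$.
\end{corollary}

\begin{proof}
The map $\dive:W_f^j\to H_f^{j-1}$ is determined by the cones that the simplices form at $f$, and by which facets of these cones lie on $\partial\Omega$. Only finitely many such configurations occur. The norm of $H_f^i$ is comparable to $h_f^{i+d/2}$ times the Euclidean norm of the coefficients. So $\tmin$ is bounded below, and Theorem \ref{lower} applies.
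\end{proof}

This covers the $p$-version on any fixed mesh. It also covers the Freudenthal refinements and the conforming newest vertex bisection refinements of a fixed mesh, since these produce finitely many simplices up to translation and dilation.

\section{Sharpness}\label{sharp}

\subsection{The dependence on the mesh}

\begin{theorem}\label{upper}
For $d\ge2$ and $k\ge k_d$ we have $\beta\le C\,\tmin$, where $C$ depends only on $d$ and the shape regularity.
\end{theorem}

\begin{proof}
Since $\beta\le\sqrt d$, we may assume $\tmin<1$. Then $\tmin=\Theta_{i_0+1}(f_0)$ for some face $f_0$ of codimension $c_0$ and some $i_0<m_{c_0}$. There is $g\in\dive W_{f_0}^{i_0+1}$ of norm one, all of whose preimages have norm at least $\tmin^{-1}$. We shall construct a small pressure whose Taylor term of order $i_0$ on $f_0$ is a multiple of $g$.

Scale so that $h_{f_0}=1$. The construction stays within a bounded number of layers of elements around $f_0$, where all diameters are $\simeq1$. On such simplices and on their faces, polynomials of degree $k$ satisfy $\|\nabla p\|_{L^2(T)}\lesssim k^2\|p\|_{L^2(T)}$ and $\|p\|_{L^2(\partial T)}\lesssim k\|p\|_{L^2(T)}$; see \cite{Di,WH}. Hence, for $f\subset T$ of codimension $c$ and $|\gamma|<m_d$,
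\begin{equation}\label{inverse}
\|\partial^\gamma p\|_{L^2(f)}\lesssim k^{c+2|\gamma|}\|p\|_{L^2(T)} .
\end{equation}
For a vertex, the norm on the left is the absolute value.

\emph{Step 1: two polynomials.} Let $n=2^{d-1}$ and $k'=1+\lfloor(k-1-n)/(2n^2)\rfloor$, so that $k'\simeq k$. Define
\[
\chi(s)=\Big(\frac{\sin^2k'\theta}{k'^2\sin^2\theta}\Big)^{2n},\qquad s=\sin^2\theta .
\]
This is a polynomial of degree $2n(k'-1)$ with $\chi(0)=1$. On $[0,1]$ it satisfies $0\le\chi\le\min\{1,(k'^2s)^{-2n}\}$. So $\int_0^1\chi^2s^{e-1}ds\lesssim k^{-2e}$ for $1\le e\le2n$.

Next, let $f$ have codimension $c\ge1$ and $\nu=d+1-c$ vertices. There is a monomial $\zeta_f$ of degree $n$ in $(\lambda_a)_{a\in\V(f)}$ in which any $t\ge1$ exponents add up to at least $2^{t-\nu}n=m_{c+t}$. This is clear for $\nu=1$. For $\nu\ge2$, take a power of two $P$ with $\nu\le P\le2\nu-2\le n$, and make all exponents at least $n/P$. This works because $t/(2\nu-2)\ge2^{t-\nu}$ for $1\le t<\nu$. It follows that $\zeta_f$ vanishes to order $m_{c'}$ on every face of codimension $c'>c$.

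\emph{Step 2: an extension.} Let $f\in\Sh$ have codimension $c$, and let $i<m_c$ and $n'\ge n$. Let $\delta:f\to H_f^i$ be a polynomial of degree at most $n'-i$ such that
\begin{equation}\label{datum}
\delta\text{ vanishes to order }m_{\operatorname{codim}f'}-i\text{ on each proper face }f'\text{ of }f .
\end{equation}
Write $\delta$ as a form $\sum_{|\alpha|=n'-i}\lambda^\alpha\delta_\alpha$, with $\delta_\alpha\in H_f^i$. Let $\mathcal E\delta=\chi(\sigma_f)\sum\lambda^\alpha\delta_\alpha$ on $\Omega_h(f)$, and $\mathcal E\delta=0$ elsewhere. This function has degree at most $n'+\deg\chi$, vanishes to order $i$ on $f$, and satisfies $J_f^i\mathcal E\delta=\delta$. By homogeneity,
\begin{equation}\label{layer}
\|\mathcal E\delta\|_{L^2(\Omega)}^2\lesssim\|\delta\|_{L^2(f)}^2\int_0^1\chi^2s^{2i+c-1}ds\lesssim k^{-2(c+2i)}\|\delta\|^2_{L^2(f)} .
\end{equation}
Moreover, $\mathcal E\delta$ vanishes to order $m_{c'}$ on every face $f'\ne f$ of codimension $c'\ge c$. For $f'\subset f$ this follows from \eqref{datum}. Otherwise $f\cap f'$ is empty or has codimension greater than $c'$. In both cases each $\lambda^\alpha$ that occurs has degree at least $2m_{c'}-i\ge m_{c'}$ in the $\lambda_a$ with $a\notin\V(f')$.

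\emph{Step 3: the pressure.} Let $\zeta=\zeta_{f_0}/\lambda_a^{i_0}$ for some $a\in\V(f_0)$, and start from $q=\mathcal E(\zeta g)$ with $n'=n$. Order the pairs $(c,i)$ with $0\le i<m_c$ by decreasing $c$, and then by increasing $i$. There are fewer than $n$ of them. By Step 2, $q$ satisfies \eqref{cond}, with $j=i+1$, for all pairs up to and including $(c_0,i_0)$.

We treat the later pairs $(c,i)$ in turn. For each $f$ of codimension $c$, let $\delta_f(x)$ be the component of $J_f^iq(x)$ orthogonal to $\dive W_f^{i+1}$. We claim that $\delta_f$ satisfies \eqref{datum}. Let $f'$ be a proper face of $f$, of codimension $c'$. Then $q$ already satisfies \eqref{cond} on $f'$. With $D_j$ the divergence on $W_{f'}^j$, set
\[
u(y)=\sum_{j=1}^{m_{c'}}\Big(D_j^+J_{f'}^{j-1}q(\pi_{f'}y)\Big)(y),\qquad y\in\Omega_h(f'),
\]
where $J_{f'}^{j-1}q$ is extended as a polynomial to the affine hull of $f'$. Preimages of minimal norm have no component tangent to $f'$. Hence $\dive u$ is the sum of the Taylor terms of $q$, and $q-\dive u$ vanishes to order $m_{c'}$ on $f'$. By Lemma \ref{taylor}, $\delta_f$ does not change when $q$ is replaced by $q-\dive u$. This proves the claim.

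Now replace $q$ by $q-\sum_f\mathcal E\delta_f$, taking for $n'$ the current bound on the degree. This enforces \eqref{cond} for $(c,i)$ and leaves the Taylor terms of all earlier pairs unchanged. By \eqref{inverse} and \eqref{layer}, the $L^2$ norm grows by at most a bounded factor.

At the end the degree is at most $n+n\deg\chi\le k-1$. To make the mean zero, choose $T\in\Th(f_0)$ and a facet $F$ of $T$, and subtract a multiple of $\zeta_F$ on $T$. This changes none of the Taylor terms in \eqref{cond}. We have found $q\in Q_h^{k-1}$ with
\[
J_{f_0}^{i_0}q=\zeta g,\qquad\|q\|_{L^2(\Omega)}\lesssim k^{-c_0-2i_0} .
\]

\emph{Step 4: conclusion.} By Theorem \ref{lower}, $q\in\dive V_h^k$. Let $v\in V_h^k$ be any field with $\dive v=q$. For $x\in f_0$ the field $L_xv\in W_{f_0}^{i_0+1}$ has divergence $\zeta(x)g$, so its norm is at least $|\zeta(x)|/\tmin$. Take the $L^2(f_0)$ norm in $x$, and apply \eqref{inverse} to $\nabla v$. This gives $1\lesssim\tmin k^{c_0+2i_0}\|\nabla v\|_{L^2(\Omega)}$. Hence $\|q\|_{L^2(\Omega)}\lesssim\tmin\|\nabla v\|_{L^2(\Omega)}$, as required.
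\end{proof}

\subsection{The degree}

Let $a=(0,0,1)$, $b=(0,0,-1)$ and $y_i=\rho_i(\cos\frac{i\pi}3,\sin\frac{i\pi}3,0)$, where $\rho_i=1$ for even $i$ and $\rho_i=t$ for odd $i$. For $t$ near $1$, the six tetrahedra $T_i=[a,b,y_{i-1},y_i]$ form a mesh of a convex bipyramid. The shape regularity and the constant in Proposition \ref{BR} are uniform in $t$.

\begin{proposition}
On these meshes $\tmin$ is bounded below for $t$ near $1$. Nevertheless, for $k=5$ we have $\beta\to0$ as $t\to1$, $t\ne1$. For $t=1$ we have $\dive V_h^5\ne Q_h^4$.
\end{proposition}

\begin{proof}
Adjacent boundary facets are not coplanar. Therefore:
\begin{equation}\label{par}
\text{a vector orthogonal to }\nabla\lambda_b|_{T_i}\text{ and }\nabla\lambda_b|_{T_{i+1}}\text{ is parallel to }y_i-a .
\end{equation}
The same holds with $a$ and $b$ exchanged.

By Lemma \ref{codim2}, $\Theta\simeq1$ on all edges. At the vertices it suffices, by continuity of singular values, to show that the local maps have rank independent of $t$. We have $W_{y_i}^1=0$, $W_{y_i}^2=\lambda_a\lambda_b\R^3$ and $W_a^1=\lambda_b\R^3$. On these spaces the divergence is injective by \eqref{par}. A field $\lambda_b(u_0\lambda_b+\sum_{i=1}^6 u_i\lambda_{y_i})\in W_a^2$ is divergence free exactly when there are scalars $s_i$ with
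\[
u_i=s_i(y_i-a),\qquad s_{i-1}+s_i=-2u_0\cdot\nabla\lambda_b|_{T_i}\qquad(1\le i\le6,\ s_0=s_6).
\]
This system for the $s_i$ is solvable if and only if $u_0$ is orthogonal to $\sum(-1)^i\nabla\lambda_b|_{T_i}$. That vector is invariant under rotation by $2\pi/3$ about the axis and is orthogonal to $b-a$, so it is zero. The kernel thus has dimension four for every $t$. The vertex $b$ is symmetric to $a$. Hence $\tmin\gtrsim1$.

Let $Y_t$ be the space of $v\in V_h^5$ whose divergence vanishes on all edges. Let $M_t\subset\R^6$ consist of the vectors $(\int_{T_i}\dive v)_i$ with $v\in Y_t$; their entries add up to zero. We claim that $\dim M_t=5$ for $t\ne1$, and that $((-1)^i)_i\notin M_1$.

Let $F_i=[a,b,y_i]$, with unit normal $n_i$ pointing into $T_{i+1}$. By the proof of Lemma \ref{codim2}, given numbers $u_i\cdot n_i$ come from a divergence free field $w=\sum u_i\lambda_{y_i}\in W^1_{[a,b]}$ if and only if
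\begin{equation}\label{alt}
\sum_{i=1}^6(-1)^i\,\frac{u_i\cdot n_i}{\rho_i}=0 .
\end{equation}
For such $w$ we have $\lambda_a^2\lambda_b^2w\in Y_t$, and the flux $\phi_i$ of this field through $F_i$ is a fixed multiple of $\rho_iu_i\cdot n_i$. So all fluxes with $\sum(-1)^i\phi_i/\rho_i^2=0$ occur. If $t\ne1$, any fluxes can be made to satisfy this relation by adding a common constant. That does not change the integrals $\int_{T_i}\dive v=\phi_i-\phi_{i-1}$. Hence $\dim M_t=5$.

Let $t=1$, and suppose that $v\in Y_1$ has $\int_{T_i}\dive v=(-1)^i$. Let $O$ be the rotation by $\pi/3$ about the axis. Replacing $v$ by $\frac16\sum_{l=0}^5(-O)^{-l}v(O^l\,\cdot\,)$, we may assume $v(Ox)=-Ov(x)$. Then $v=0$ on $[a,b]$. Write $v=\lambda_a\lambda_bp$, with $p$ continuous and piecewise cubic. On $[a,y_i]$ we have $0=\dive v=\lambda_a\,p\cdot\nabla\lambda_b$ from both sides, so $p\cdot n_i=0$ there by \eqref{par}. The same holds on $[b,y_i]$. Thus the cubic $p\cdot n_i$ vanishes on $\partial F_i$, and there is a constant $\gamma$ such that
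\[
v\cdot n_i=(-1)^i\gamma\,\lambda_a^2\lambda_b^2\lambda_{y_i}\quad\text{on }F_i .
\]
The field $J^1_{[a,b]}v(0)\in W_{[a,b]}^1$ is divergence free and has $u_i\cdot n_i=(-1)^i\gamma/16$. Now \eqref{alt} gives $\gamma=0$, so all fluxes vanish. This contradiction proves the claim. In particular, the function equal to $(-1)^ib_{T_i}$ on $T_i$ belongs to $Q_h^4$ but not to $\dive V_h^5$.

By Proposition \ref{bubble}, $\dive Y_t$ contains all piecewise quartics that vanish on the edges and have zero element averages. These form a space of fixed dimension $n_0$. So the rank of $\dive$ on $V_h^5$ is
\[
\operatorname{codim}Y_t+n_0+\dim M_t .
\]
The first term is the rank of a matrix that depends continuously on $t$, so it is at least $\operatorname{codim}Y_1$ for $t$ near $1$. The rank of $\dive$ therefore drops at $t=1$. Consequently its smallest positive singular value $\beta$ tends to zero.
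\end{proof}

\section{Appendix: Proofs of Lemmas \ref{taylor} and \ref{codim2}}

\begin{proof}[Proof of Lemma \ref{taylor}]
Let $c=\operatorname{codim}f$. Let $\dive_fv=\sum_l t_l\cdot\partial_{t_l}v$, where $\{t_l\}$ is an orthonormal basis of the directions of $f$. Put
\[
g=J_f^{j-1}(\dive_fv)(x),\qquad L_xv=J_f^jv(x)+\frac{g\,y^\perp}{c+j-1} .
\]
If $y$ lies in a face that contains $f$, then $y^\perp$ and the $t_l$ are tangent to that face. So $L_xv(y)$ depends only on the restriction of $v$ to that face. It follows that $L_xv$ is continuous and vanishes on the boundary facets containing $f$. Differentiation gives $\dive J_f^jv(x)=J_f^{j-1}(\dive v-\dive_fv)(x)$. By Euler's identity, $\dive(g\,y^\perp)=(c+j-1)g$. These two identities prove the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{codim2}]
This is the planar computation of \cite{SV,GS}. Scale so that $h_f=1$, and let $y_{i-1},y_i$ be the vertices of $T_i$ outside $f$. The elements of $W_f^1$ are the fields $w=\sum_{i\in I}u_i\lambda_{y_i}$ with $u_i\in\R^d$. For $a\in\V(f)$, the field $(y_i-a)\lambda_{y_i}$ is tangent to $T_i\cap T_{i+1}$. Its divergence is one on $T_i\cup T_{i+1}$ and zero elsewhere. Using these fields for $i<N$, every element of $\ker A_f$ has a preimage of comparable norm. So if $A_f\circ\dive=0$, the range is $\ker A_f$ and $\Theta(f)\simeq1$. Otherwise the range is $H_f^0$ and $\Theta(f)\simeq\|A_f\circ\dive\|$. It remains to show that $\|A_f\circ\dive\|\simeq s(f)$.

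Suppose that $f\not\subset\partial\Omega$ and $N$ is odd. The field above with $i=N$ shows that $\|A_f\circ\dive\|\simeq1$. Also $s(f)\simeq1$, because a small $s(f)$ forces every $\theta_i+\theta_{i+1}$ to be near $\pi$, and hence $N=4$.

In all other cases, with $n_i$ the unit normal to $T_i\cap T_{i+1}$ pointing into $T_{i+1}$,
\[
A_f(\dive w)=\sum_{i\in I}(-1)^iu_i\cdot\big(\nabla\lambda_{y_i}|_{T_i}-\nabla\lambda_{y_i}|_{T_{i+1}}\big)
=\sum_{i\in I}(-1)^i\frac{\sin(\theta_i+\theta_{i+1})}{|y_i^\perp|\sin\theta_i\sin\theta_{i+1}}\,u_i\cdot n_i .
\]
The denominators are $\simeq1$ by shape regularity, which gives the claim.
\end{proof}

\end{document}
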